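\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

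\begin{document}

\title[Sectors of real analytic flows]{Sectorial decomposition of real analytic flows\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be a real analytic vector field vanishing at the origin of $\R^n$, with no restriction on $n$ or on the singularity. We prove that the trajectories which tend to the origin without oscillating or twisting are carried by finitely many disjoint invariant cells. This extends to every dimension the finiteness of the parabolic sectors in Poincar\'e's planar theorem. It applies to all non-oscillating trajectories of analytic gradients. A polynomial example shows that the corresponding finiteness of elliptic sectors already fails in dimension three.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Near an isolated singular point which is not of centre-focus type, a planar analytic vector field has finitely many parabolic, elliptic and hyperbolic sectors. This theorem goes back to Poincar\'e and Bendixson (see \cite{Dum}).

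Alonso-Gonz\'alez and Sanz S\'anchez \cite{AS} formulate the problem in $\R^n$. They call a neighbourhood of the singular point \emph{stratifiable} if it has a finite stratification into connected invariant analytic manifolds, each of one of the three types. They construct such neighbourhoods for $n=3$ when the reduction of singularities is non-dicritical, hyperbolic, acyclic, of Morse--Smale type and free of saddle resonances.

We ask what remains of Poincar\'e's theorem when neither the dimension nor the reduction is restricted. The answer is that the finiteness of the families of incoming and outgoing trajectories survives, while the finiteness of their intersections does not.

We first need an analogue of the characteristic orbits of the plane. Throughout, ``subanalytic'' means globally subanalytic, and a linear subspace is identified with its orthogonal projector.

\begin{definition}
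A bounded curve $\g(t)$, $t\ge0$, is \emph{non-oscillating} if every subanalytic function has eventually constant sign along it. If $B(t)$ is a field of linear subspaces, the pair $(\g,B)$ is \emph{non-oscillating} if the same holds for every polynomial in the entries of $B$ whose coefficients are subanalytic functions of $\g$.

A trajectory $\g$ of $\xi$ is \emph{straight} if $(\g,B)$ is non-oscillating for every field $B$ that contains $\xi(\g)$ and is transported by the linearized flow.
\end{definition}

Straightness is unchanged by subanalytic changes of coordinates and of speed. In the plane, $B$ is the tangent line or the whole plane, and the straight trajectories tending to $0$ are the characteristic orbits. In higher dimension the condition also rules out infinitesimal winding around $\g$; compare the interlaced pencils of \cite{CMS}.

A \emph{cell} is an embedded $C^k$ submanifold diffeomorphic to a Euclidean space.

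\begin{theorem}[Main result]\label{th:main}
Let $\xi$ be a real analytic vector field near $0\in\R^n$ with $\xi(0)=0$. Let $k\ge1$ and let $U$ be a neighbourhood of $0$. There are finitely many pairwise disjoint cells $W_1,\dots,W_m\subset U\setminus\{0\}$ of class $C^k$ such that:
\begin{enumerate}[(i)]
\item each $W_j$ is positively invariant, and all its trajectories tend to $0$;
\item every straight trajectory tending to $0$ enters one of the $W_j$.
\end{enumerate}
\end{theorem}

The singular point need not be isolated. Say that $\xi$ is \emph{non-monodromic} in an open ball $U$ about $0$ if every half-trajectory contained in $U\setminus\{0\}$ tends to $0$ and is straight. Let $S^+$ and $S^-$ be the sets of points of $U\setminus\{0\}$ whose positive, respectively negative, half-trajectory stays in $U$. Saturating the cells of $\xi$ and of $-\xi$ inside $U$ gives the following.

\begin{corollary}\label{cor:sectors}
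If $\xi$ is non-monodromic in $U$, then $S^\pm$ is a finite disjoint union of connected, invariant, injectively immersed $C^k$ manifolds $S^\pm_j$. Thus $U\setminus\{0\}$ is partitioned into finitely many invariant sets: the elliptic sets $S_i^+\cap S_j^-$, the parabolic sets $S_j^\pm\setminus S^\mp$, and one hyperbolic set.
\end{corollary}

A question going back to Thom asks whether the trajectories of an analytic gradient that tend to a point form a stratified set; see \cite{Mou,Sza} for what is known about this set. A second problem is the conjecture that all these trajectories are non-oscillating \cite{Mou,Kur}; see \cite{DJK} for a recent account. Our theorem links the two.

\begin{corollary}\label{cor:gradient}
If $\xi$ is the gradient of an analytic function for an analytic metric, the cells of Theorem~\ref{th:main} capture every non-oscillating trajectory tending to $0$. Hence, for any gradient satisfying the non-oscillation conjecture, the stable set of $0$ is a finite disjoint union of connected, invariant, injectively immersed $C^k$ manifolds.
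\end{corollary}

One cannot go on to split the sets of Corollary~\ref{cor:sectors} into finitely many connected manifolds.

\begin{theorem}\label{th:example}
There is a polynomial vector field on $\R^3$, non-monodromic in a ball about an isolated singular point, which has infinitely many isolated homoclinic loops shrinking to that point. No small neighbourhood of the point is stratifiable.
\end{theorem}

\begin{remark}
Theorem~\ref{th:main} does not contain the theorem of \cite{AS}. Our cells are $C^k$ rather than analytic, we prove no frontier condition, and we make no claim about trajectories that are not straight.
\end{remark}

The proof alternates two operations: reduction of singularities, and restriction to a centre manifold. Centre manifolds are only formal, so we need reduction of singularities over excellent rings, in every dimension.

In dimension three, reduction is due to Panazzolo \cite{Pan} and McQuillan--Panazzolo \cite{MP}; see also \cite{CRS}, and \cite{CMR} for reduction along a non-oscillating trajectory. We know of no published source in higher dimension (see the survey in \cite{ABTW}), so we prove the version we need. Section~\ref{sec:formal} gives the formal part, using Hironaka's idea of maximal contact. Section~\ref{sec:reduction} globalizes it in the manner of Zariski. Section~\ref{sec:proof} proves Theorem~\ref{th:main}, and Section~\ref{sec:examples} proves Corollary~\ref{cor:gradient} and Theorem~\ref{th:example}.

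\section{Formal systems of vector fields}\label{sec:formal}

Let $(O,\m,\kappa)$ be a complete regular local ring of dimension $n$ containing $\Q$. Derivations of $O$ are not required to vanish on a coefficient field.

\subsection{Centres, systems and blow-ups}

A \emph{centre} $P$ is given by a regular system of parameters $x_1,\dots,x_n$ and rational weights $w_i\ge0$. We write $P^a$ for the ideal generated by the monomials $x^\alpha$ with $\alpha\cdot w\ge a$, and $P(f)$ for the corresponding valuation. Any regular system of parameters with $y_i\in P^{w_i}$ defines the same centre. Indeed, an automorphism of a Noetherian ring that maps an ideal into itself maps it onto itself.

A derivation $Y$ has \emph{order} $\ge a$ if $YP^c\subset P^{c+a}$ for all $c$. Equivalently, $YO\subset P^a$ and $Yx_i\in P^{a+w_i}$ for all $i$.

A \emph{system} $\SC$ with denominator $q$ is a set of marked functions $(f,a)$ and marked derivations $(Y,a)$, whose marks lie in $\frac1q\Z$ and are bounded above. A centre is \emph{admissible} if each element has order at least its mark. The system is \emph{trivial} if the centre with zero weights is admissible, and \emph{exhausted} if no centre is admissible.

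The \emph{closure} $\langle\SC\rangle=(F^a,\fg^a)$ is the smallest pair of decreasing filtrations by additive groups, of functions and of derivations, that contains $\SC$ and satisfies
\[
F^0=O,\quad F^aF^b+\fg^a(F^b)\subset F^{a+b},\quad F^a\fg^b+[\fg^a,\fg^b]\subset\fg^{a+b},
\]
together with $Yg/g\in F^a$ whenever $Y\in\fg^a$, $g\neq0$ and $Yg\in gO$. It has the same admissible centres as $\SC$.

Let $P$ be admissible with $w\ne0$, and let $d$ be a positive multiple of $q$ with all $dw_i\in\N$. For each $j$ with $w_j>0$ consider the regular ring
\[
C=O[r,\,x_1/r^{dw_1},\dots,x_n/r^{dw_n}],\qquad r^{dw_j}=x_j .
\]
Let $O'$ be its completion at a prime lying over $\m$, and put $s=r^d$. The \emph{transform} $\SC'$ consists of the pairs $(f/s^a,a)$ and $(Y/s^a,a)$. These are regular on $O'$, and $Y'=Y/s^a$ preserves the ideal $(r)$. For marks $a$ and $b$ we have
\begin{equation}\label{eq:bracket}
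\frac{[Y,Z]}{s^{a+b}}=[Y',Z']+b\,\frac{Y's}{s}Z'-a\,\frac{Z's}{s}Y',\qquad \frac{Yf}{s^{a+b}}=Y'f'+b\,\frac{Y's}{s}f'.
\end{equation}
Hence the transform of $\langle\SC\rangle$ lies in $\langle\SC'\rangle$.

The \emph{solvable} systems form the smallest class with two properties. Exhausted systems are solvable. A system is solvable if, for some choice of $P$ and $d$, all its transforms are solvable. This notion depends only on the closure and on $q$. The definition gives:

\begin{itemize}
\item[$(*)$] If $\SC\subset\TC$, with $\TC$ solvable and $\SC$ not, then some finite sequence of $\TC$-admissible blow-ups exhausts $\TC$ and leaves $\SC$ unsolvable.
\end{itemize}

\begin{theorem}\label{th:formal}
Every non-trivial system is solvable.
\end{theorem}

We argue by induction on $n$, the case $n=0$ being clear. Let $\SC_b$ denote $\SC$ together with all derivations of $O$, marked by $-b$; we enlarge $q$ if necessary. Its admissible centres are those of $\SC$ whose weights are all $\le b$.

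\subsection{The least weight}

The next lemma is a formal version of the privileged coordinates of sub-Riemannian geometry; compare \cite{LM}.

\begin{lemma}\label{lm:orbit}
Suppose that the closure of $\SC_b$ satisfies $F^a\subset\m$ for all $a>0$. Then $\SC_b$ has an admissible centre $P$ with weights in $\frac1q\N$, and there are $Y_i\in\fg^{-w_i}$ such that $Y_ix_j\equiv\delta_{ij}\bmod\m$ and
\[
P(f)=\min\{\alpha\cdot w:\ Y_1^{\alpha_1}\cdots Y_n^{\alpha_n}f\notin\m\}.
\]
\end{lemma}

\begin{proof}
Write a bar for residue classes. The values of the $\fg^{a}$ filter the tangent space $(\m/\m^2)^*$. They vanish for $a>0$ and span it for $a=-b$. Choose $Y_i\in\fg^{-w_i}$ whose values form an adapted basis. The map $f\mapsto\sum\overline{Y^\alpha f}\,u^\alpha/\alpha!$ is a ring isomorphism $O\to\kappa[[u]]$. The preimages $x_i$ of the $u_i$ define $P$.

We claim that $\overline{Z_1\cdots Z_lf}=0$ if $f\in P^c$, $Z_j\in\fg^{a_j}$ and $c+\sum a_j>0$. By induction on $l$, this residue is symmetric in the $Z_j$, and hence multilinear.

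It vanishes if some $Z_j$ has value zero. To see this, move $Z_j$ to the left. If $a_j>0$, it maps $O$ into $\m$. If $a_j\le0$, it is applied to an element of $\m$, by induction.

We may therefore replace each $Z_j$ by some $Y_i$ with $w_i\le-a_j$. The residue becomes $\overline{Y^\alpha f}$ with $\alpha\cdot w<c$, which is zero.

The claim shows that $\fg^a$ has order $\ge a$. Clearly $F^a\subset P^a$.
\end{proof}

Fix parameters $x$, a coefficient field, and an upper bound $A\in\frac1q\Z$ for the marks. The \emph{support} $\Sigma$ of $\SC$ is the set of $(i,\alpha,l)\in\{0,\dots,n\}\times\N^n\times\N$ with the following property. For some element of mark $\ge A-l/q$, a divisor of $x^\alpha$ occurs in $Yx_i$ (if $i\geq1$), or in $f$ or in an element of $YO$ (if $i=0$). With $w_0=0$, weights $w\ge0$ are admissible exactly when
\begin{equation}\label{eq:support}
\alpha\cdot w-w_i\ge A-l/q\qquad\text{for all }(i,\alpha,l)\in\Sigma .
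\end{equation}
The set $\Sigma$ is upward closed in $(\alpha,l)$. By Dickson's lemma, \eqref{eq:support} defines a rational polyhedron.

\begin{lemma}\label{lm:least}
If $\SC$ is not exhausted, the infimum $b(\SC)$ of $\max_iw_i$ over its admissible centres is attained.
\end{lemma}

\begin{proof}
Take a minimizing sequence of centres. Pass to a subsequence along which the weights converge and the supports converge pointwise to some $\Sigma$. The limit weights satisfy \eqref{eq:support} for $\Sigma$. So \eqref{eq:support} has a rational solution $w$ with $b:=\max w_i\le b(\SC)$.

Fix a rational $\eps>0$ and lower all marks by $\eps$. The positive weights $w_i+\eps$ then violate only finitely many of the possible inequalities, and none of these belongs to $\Sigma$. Hence, in the coordinates of a late term of the sequence, these weights give every element of $\SC_b$ an order at least its mark minus $\eps$.

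Each element of the closure arises by finitely many operations, so its order falls short of its mark by $O(\eps)$ at most. Thus $F^a\subset\m$ for $a>0$, and Lemma~\ref{lm:orbit} applies.
\end{proof}

\subsection{Contact pairs}

A \emph{contact pair} is a pair $x\in F^w\cap\m$, $Y\in\fg^{-w}$, with $w\ge0$ and $Yx$ a unit.

\begin{lemma}\label{lm:contact}
A non-trivial system whose closure has a contact pair is solvable.
\end{lemma}

\begin{proof}
Normalize $Yx=1$ and add the pair to $\SC$. Then $O=\bar O[[x]]$ with $\bar O=\ker Y$, and $Y=\partial_x$. Expand the elements $(f,a)$ and $(Z,a)$ of $\SC$ as
\[
f=\sum x^jf_j,\qquad Z=\sum x^j(Z_j+c_j\partial_x).
\]
Let $\bar\SC$ be the system on $\bar O$ formed by $(f_j,a-jw)$, $(Z_j,a-jw)$ and $(c_j,a+w-jw)$.

An admissible centre of $\bar\SC$, together with $x$ of weight $w$, is admissible for $\SC$. Conversely, let $P$ be admissible for $\SC$. Since $\partial_xx=1$, we may use $x$ as one of its parameters of weight $w$. The projector $\sum(-x)^j\partial_x^j/j!$ onto $\bar O$ preserves each $P^a$, so we may take the other parameters in $\bar O$. Thus $P$ comes from an admissible centre of $\bar\SC$.

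If $\bar\SC$ is trivial, then $w>0$, and blowing up $x$ alone exhausts $\SC$. Otherwise $\bar\SC$ is solvable by induction on $n$, and we follow its blow-ups, adjoining $x$ each time.

Where $x'=x/s^w$ is a unit, $\SC'$ is exhausted. At the other points $O'=\bar O'[[x']]$. There the system $\overline{\SC'}$ is obtained from $(\bar\SC)'$ by replacing $c_j'$ with $c_j'-wZ_{j-1}'(s)/s$, which does not change the closure. The lemma follows by induction on the solvability of $\bar\SC$.
\end{proof}

Call a derivation \emph{inner} if it is a finite sum $\sum[Y_j,Z_j]$ with $Y_j\in\fg^{a_j}$, $Z_j\in\fg^{-a_j}$ and $a_j>0$.

\begin{lemma}\label{lm:engel}
Let $b=b(\SC)>0$, and let $P$ be given by Lemma~\ref{lm:orbit}. Suppose that $\langle\SC_b\rangle$ has no contact pair. Then all $w_i>0$, $F^a\subset P^{a+1/q}$ for $a>0$, and inner derivations map $O$ into $\m$. Moreover, some inner derivation acts non-nilpotently on some $G_a=P^a/P^{a+1/q}$.
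\end{lemma}

\begin{proof}
If $w_i=0$, then $(x_i,Y_i)$ is a contact pair. If $f\in F^a$ has order exactly $a>0$, then some $Y^\alpha f$ with $\alpha\cdot w=a$ is a unit, and removing the leftmost factor produces a contact pair. For the same reason $Z_jY_jf\in\m$, while $Y_jZ_jf\in F^{a_j}\subset\m$. This proves the first assertions.

Suppose now that all inner derivations act nilpotently on all $G_a$. Let $G=\bigoplus G_a$, a positively graded polynomial ring over $\kappa$. Let $\fh_a$ consist of the derivations of degree $a$ of $G$ induced by $\fg^a$. They are $\kappa$-linear for $a\neq0$. Let $\fn$ be the ideal of $\fh=\bigoplus\fh_a$ generated by the $\fh_a$ with $a\ne0$. Its degree zero part is induced by inner derivations.

\emph{Claim.} $G$ has homogeneous coordinates, arranged in consecutive blocks, such that $\fh$ maps each coordinate to a linear form in its own block plus a polynomial in the earlier blocks.

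Let $\fn'\subset\fn$ be the subalgebra vanishing at the origin. Its homogeneous elements act nilpotently on the tangent space $\fn/\fn'$. By Jacobson's form of Engel's theorem \cite[II.2]{Jac}, they kill a common non-zero homogeneous vector, represented by some $N\in\fn$.

The map $f\mapsto(u\mapsto(uf)(0))$ identifies the completion of $G$ with the linear forms on the enveloping algebra $U(\fn)$ that vanish on $\fn'U(\fn)$; see \cite{GS}. So the rule $(uZf)(0)=(Nuf)(0)$ defines a non-zero homogeneous derivation $Z$ commuting with $\fn$.

A $\kappa$-derivation commuting with $\fn$ is determined by its value at the origin. Hence the centralizer of $\fn$ lives in negative degrees. Its piece of lowest degree is abelian and is normalized by $\fh$. Rectifying this piece, we get $G=G'[t_1,\dots,t_p]$, the piece being spanned by the $\partial_{t_i}$. Then $\fh$ preserves $G'$ and maps each $t_i$ into $G'+\sum\kappa t_j$. The hypotheses pass to $G'$, and the claim follows by induction.

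Give the coordinates of the $l$th block the auxiliary degree $u_i=\lambda^l$. For $\lambda$ large, no element of $\fh_a$ with $a\le A$ increases this degree. Lift the coordinates to $O$ and give them the weights $w_i-\eps u_i$.

The initial terms of the derivations of $\SC$ satisfy the required inequalities by the choice of $u$. All other terms exceed their required order by at least $1/q$ for $P$; this includes the marked functions and the ideals $YO$ of positive mark. The new orders are at least $1-O(\eps)$ times the old ones, and the marks are bounded above. So for small rational $\eps>0$ we obtain an admissible centre with all weights $<b$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:formal}}

Suppose that $\SC$ is non-trivial and unsolvable, and put $b=b(\SC)>0$. All its unsolvable iterated transforms have dimension $n$. We claim that one of them has $b(\SC')>b$.

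Assume not. Consider only blow-ups with $d$ divisible by the denominator $q$ of $\SC_b$. For every unsolvable iterated transform $\SC'$, the system $(\SC')_b$ is not exhausted. By Lemma~\ref{lm:contact} and $(*)$, its closure has no contact pair.

Lemma~\ref{lm:engel} applies to $\SC$. Among all these $\SC'$, centres $P$ from Lemma~\ref{lm:orbit}, and inner derivations $h$ that are non-nilpotent on some $G_w$, choose one with $w\in\frac1q\N$ minimal. Here $w>0$, because $hO\subset\m$. Rename this transform $\SC$.

Put $I_0=O$, $I_{l+1}=h(I_l)O$ and $I=\bigcap I_l$. By Chevalley's lemma $I_l\subset I+\m^j$ for $l\gg j$. It follows that $I\subset h(I)O$. It also follows that the image of $I$ in $\m/\m^2$ contains the subspace on which $h$ is invertible.

If $a=P(I)$, the non-zero image $V$ of $I$ in $G_a$ satisfies $V\subset hV$. Hence $a\ge w$. By the minimality of $w$, the operator $h$ is nilpotent on the decomposable elements of $G_w$. So it is non-nilpotent on the linear forms of weight $w$. Therefore some $x\in I$ has $Y_ix\notin\m$ for an index $i$ with $w_i=w$.

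Thus $\TC=\SC_b\cup\{(f,w):f\in I\}$ has a contact pair. By $(*)$, some sequence of blow-ups exhausts $\TC$ and leaves an unsolvable $\SC'$. Let $s$ be the product of the factors $r^d$ of these blow-ups, let $I'=IO'/s^w$, and let $P'$ be the centre given by Lemma~\ref{lm:orbit} for $(\SC')_b$. Since $\TC'$ is exhausted, $P'(I')<w$.

Write $h=\sum[Y_j,Z_j]$, and put $p_j=Y_j's/s\in F'^{a_j}$ and $z_j=Z_j's/s\in O'$. By \eqref{eq:bracket},
\[
h=\sum[Y_j',Z_j']-\sum a_j(p_jZ_j'+z_jY_j').
\]
There is no contact pair, so $P'(p_j)>a_j$ and the last sum has positive order. Thus $h$ acts on the graded ring of $P'$ as an inner derivation. Furthermore
\[
hs/s=\sum(Y_j'z_j-Z_j'p_j-2a_jp_jz_j)\in\m'.
\]
Hence $I'\subset h(I')O'+\m'I'$, and Nakayama's lemma gives $I'\subset h(I')O'$. As above, $h$ is non-nilpotent in degree $P'(I')<w$. This contradicts the choice of $w$ and proves the claim.

Iterating, we obtain transforms $\SC_1,\SC_2,\dots$ with the same marks and with $b(\SC_1)<b(\SC_2)<\cdots$. Let $\Sigma_i$ be the support of $\SC_i$ in the coordinates of a centre attaining $b(\SC_i)$. Antichains of monomial ideals are finite \cite{Mac}, and ascending chains stabilize. So there are $i<j$ with $\Sigma_j\subset\Sigma_i$. By \eqref{eq:support}, $b(\SC_j)\le b(\SC_i)$, a contradiction. \qed

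\section{Reduction of singularities}\label{sec:reduction}

A derivation $X$ of a regular local ring $O$ is \emph{nilpotent} if $XO\subset\m$ and $X$ is nilpotent on $\m/\m^2$. Otherwise it is \emph{elementary}.

Let $S$ be an integral, normal, excellent $\Q$-scheme of finite dimension, and let $X$ be a derivation of its function field $L$. Let $U\subset S$ be the complement of an effective Cartier divisor. Assume that $U$ is regular and that $X$ is regular and elementary on $U$. For a divisorial valuation $v$ put
\[
\delta(v)=\inf_{g\in L^*}v(Xg/g).
\]

We use the following standard facts.
\begin{enumerate}[(a)]
\item The number $\delta(v)$ is unchanged in finite extensions of $L$. It is $\ge0$ exactly when $X$ preserves the valuation ring and its maximal ideal. Derivations extend to normalizations \cite{Sei}.
\item A derivation of an excellent regular local ring is nilpotent if and only if $\delta(v)>0$ for some divisorial $v$ centred at $\m$ (compare \cite{MP}). In one direction, use the weights $n+1,\dots,2n$ in coordinates that triangularize the linear part. In the other, $v(X^lf)\to\infty$, so $X^lf\in\m^2$ for large $l$ by Izumi's inequality.
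\item On a regular excellent scheme of dimension $n$ the nilpotent locus is closed. It is defined by $\ord Xf\ge1$ and $\ord X^{n+1}f\ge2$ for all $f$.
\item Adic completions of excellent rings are excellent \cite{KS}.
\item Pairs formed by an excellent reduced $\Q$-scheme and a divisor have a projective resolution. It is functorial for regular morphisms and is an isomorphism where the pair already has simple normal crossings \cite{Tem}. A derivation $\partial$ preserving the pair lifts to the resolution, by functoriality applied to $e^{t\partial}$.
\end{enumerate}

\subsection{Models}

A \emph{model} is a pair $(Y,D)$. Here $Y$ is the normalized blow-up of a coherent fractional ideal on $S$ that is trivial on $U$, and $D$ is a $\Q$-Cartier divisor supported on the \emph{boundary} $Y\setminus U$. Such blow-ups are closed under composition. Models over an open subset or a local scheme of $S$ extend to $S$, by extending ideals.

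The model is \emph{stable} at $y$ if $\delta(\ord_\Gamma)\ge\ord_\Gamma D$ for every boundary prime divisor $\Gamma$ through $y$. It is \emph{reduced} at $y$ if, in addition, $\delta(v)\le v(D)$ for every divisorial $v$ centred at $y$.

Locally, let $s$ be a root of an equation of a multiple of $D$, so that $v(s)=v(D)$. Let $B$ be the normalization of $Y$ in $L(s)$, and put $\partial=X/s$. This \emph{root cover} is \'etale over $U$. Stability means that $\partial$ preserves $B$ and the ideal of the boundary.

By (b) and (e), the stable points that are not reduced form the image of the nilpotent locus of $\partial$ on the resolution of $B$. So the reduced locus is open, and it contains $U$.

\begin{theorem}\label{th:reduction}
There is a model which is reduced everywhere.
\end{theorem}

The first step is a variant of Belotto's principalization along a foliation \cite{Bel}.

\begin{lemma}\label{lm:principal}
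Let $(Y,D)$ be reduced on an open set $V\supset U$. Let $\fa$ be an ideal that is trivial on $U$, and let $V_1$ be its normalized blow-up over $V$. There are an integer $N$ and a fractional ideal $\fc$ on $V_1$, trivial on $U$, whose normalized blow-up is reduced for the divisor $D'$ given by $v(D')=v(D)+v(\fc)/N$.
\end{lemma}

\begin{proof}
On a root cover let $\fa_k=\sum_{j\le k}\partial^j(\fa B)B$. These ideals are independent of the choice of $s$, and they stabilize at some $k=\mu$. Put
\[
e(v)=\max_{k\ge1}\frac{v(\fa)-v(\fa_k)}k\ge0 .
\]
Let $f_i$ generate $\fa$, and let $g$ be a local generator of $\fa$ on $V_1$. For $N$ sufficiently divisible, the elements $1$ and $(\partial^kf_i/g)^{N/k}$, $1\le k\le\mu$, lie in $L$. They generate a fractional ideal with value $-Ne(v)$ at every valuation $v$. The integral closures of these ideals glue to the required $\fc$.

The blow-up of $\fc$ has affine charts that are finitely covered by the normalizations of the rings
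\[
B'=B[\sigma,\ \sigma^k\partial^kf_i/g:\ k\ge0],\qquad\sigma=1\ \text{ or }\ \sigma^l=g/\partial^lf_j ,
\]
on which $v(\sigma)=e(v)$. These rings are finitely generated, because the $\fa_k$ stabilize.

The element $\sigma\partial g/g$ lies in $B'$. In the second case so does
\[
\partial\sigma=\frac1l\Bigl(\frac{\sigma\partial g}g-\frac{\sigma^{l+1}\partial^{l+1}f_j}g\Bigr).
\]
It follows that $\sigma\partial$ preserves $B'$ and the boundary. This is stability for $D'$.

Finally, put $\delta_0=\delta(v)-v(D)\le0$. Then $v(\fa_k)\ge v(\fa)+k\delta_0$ for all $k$. So $e(v)\le-\delta_0$, which says that $\delta(v)\le v(D')$.
\end{proof}

\begin{lemma}\label{lm:patch}
If $(Y_i,D_i)$ is reduced on an open set $V_i\supset U$, $i=1,2$, then some model dominating both is reduced over $V_1$ and over $V_2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:principal} we may assume that $Y_2$ dominates $Y_1$. It is then the normalized blow-up of an ideal on $Y_1$. Apply that lemma to $(Y_1,D_1)$ and this ideal. On the preimage $V_1'\subset Y_2$ of $V_1$ we get a fractional ideal $\fd$, with $v(\fd)=N(v(D')-v(D_2))$, whose normalized blow-up is reduced for $D'$.

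We claim that $\fd$ is trivial on $V_1'\cap V_2$. For a boundary divisor $\Gamma$ meeting this set,
\[
\ord_\Gamma D_2\le\delta(\ord_\Gamma)\le\ord_\Gamma D'.
\]
By normality, $\fd$ is an ideal there. If it were a proper ideal, its blow-up would have a boundary divisor $\Gamma'$ over $V_2$ with
\[
\delta(\ord_{\Gamma'})\ge\ord_{\Gamma'}D'>\ord_{\Gamma'}D_2 .
\]
This is impossible, since $(Y_2,D_2)$ is reduced on $V_2$.

Now extend $\fd$ to $Y_2$, trivially on $V_2$. Blow it up and use the divisor $D_2+\frac1N\operatorname{div}\fd$.
\end{proof}

\subsection{Places}

A \emph{place} is a morphism from the spectrum of a valuation ring to $S$ that maps the generic point into $U$. It has a centre on every model. It is \emph{good} if some model is reduced at its centre.

\begin{lemma}\label{lm:finite}
Let $S'\to S$ be a finite normal cover, \'etale over $U$. A place of $S$ is good if it has a good lift to $S'$.
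\end{lemma}

\begin{proof}
By (a), reducedness is preserved by pull-back to such covers. So we may assume that the cover is Galois, with group $G$. All conjugates of the lift are good. By Lemma~\ref{lm:patch}, one model $(Y,D)$ is reduced at all their centres.

Take the normalized join of the conjugates $(Y^g,D^g)$. Blow up so that $D^\sharp=\min_gD^g$ becomes $\Q$-Cartier. Near the centres, the result is finitely covered by the normalization of the ring generated by the root covers $B^g$ and the ratios $s^g/s$, where $s$ is one of the $s^g$. The derivation $X/s=(s^g/s)\partial^g$ preserves this ring and the boundary. Moreover $\delta\le D^\sharp$. So this $G$-invariant model is reduced at the centres. By (a), so is its quotient by $G$.
\end{proof}

\begin{lemma}\label{lm:rankone}
Let $S=\Spec O$ with $O$ excellent, regular and local, and let $U=\{f\ne0\}$. Suppose that $XO\subset O$ and $Xf\in fO$. Then every place given by a local homomorphism $O\to R$, with $R$ of rank at most one, is good.
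\end{lemma}

\begin{proof}
We may take $R$ complete, with algebraically closed fraction field. The place then extends to $\hat O$. The hypotheses pass to $\hat O$, because $O\to\hat O$ is regular.

\emph{Goodness descends from $\hat O$ to $O$.} We may assume $f\in\m$. Choose $N$ such that $\m^N/f$ maps into the maximal ideal of $R$. Let $A$ be the normalization of $O[\m^N/f]$. By Lemma~\ref{lm:principal}, we may assume that a model over $\hat O$ reduced at the centre dominates the blow-up of $(f,\m^N)$.

Over $A\otimes\hat O$ this model and its divisor are given by fractional ideals lying between $(f^l)$ and $(f^{-l})$, for some $l$. Since $\m^N\subset fA$, we have $A/f^{2l}=(A\otimes\hat O)/f^{2l}$. So these ideals are extended from $A$.

The descended model has the same boundary. Divisorial valuations centred on that boundary extend with the same completion, and $X$ is continuous for them. Hence the values of $\delta$ agree, and the descended model is reduced at the centre.

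\emph{Induction.} By Theorem~\ref{th:formal}, the system $\{(X,1)\}$ on $\hat O$ is solvable. We use induction on its solvability. If it is exhausted, $X$ is elementary at $\m$, and $(\Spec O,0)$ is reduced there.

Otherwise perform the first blow-up, and lift the place to one of the rings $C$. The derivation $X$ is nilpotent at the generic point of the centre, so $f$ vanishes on the centre. Hence $C$ is \'etale over $U$, and it is finite over an affine chart of a model.

The derivation $X/s$ satisfies the hypotheses of the lemma on the local ring of $C$ at the centre of the place. By induction the place is good for this ring. By Lemma~\ref{lm:finite} it is good for $\hat O$, and hence for $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reduction}]
The Riemann--Zariski space of $S$ is quasi-compact, and reduced loci are open. By Lemma~\ref{lm:patch}, it suffices to show that every valuation $\nu$ of $L$ centred on $S$ is good. Such valuations have finite rank. As in \cite{NS}, we use induction on the rank; the trivial valuation is good.

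Let $\nu_1$ be the coarsening of $\nu$ of rank one less. Take a model $(Y,D)$ that is reduced on an open set $V\supset U$ containing the centre of $\nu_1$. Blow up the complement of $V$, so that it becomes a Cartier divisor $H$. Replace $D$ by $D-lH$ with $l$ large. The model is now stable everywhere.

Resolve a root cover near the centre of $\nu$, and extend $\nu$ to it. Let $O$ be the local ring at the centre, and let $f$ be an equation of $H$. Then $\partial f\in fO$, and $\partial$ is elementary on $\{f\ne0\}$.

The valuation induced by $\nu$ on the residue field of $\nu_1$ gives a place of rank one, as in Lemma~\ref{lm:rankone}. That lemma provides a model which is trivial over $\{f\ne0\}$ and reduced at the centre of $\nu$. It is also stable along the boundary divisors that meet $\{f\neq0\}$, since $\partial$ is tangent to them. Lemma~\ref{lm:finite} now shows that $\nu$ is good.
\end{proof}

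\section{Proof of the main result}\label{sec:proof}

\subsection{Formal fields}

Let $O=\R\{x_1,\dots,x_n\}$, and let $E$ be a union of coordinate hyperplanes, possibly empty. A \emph{sign class} is a set on which each equation of $E$ has a prescribed sign $+$, $-$ or $0$.

A \emph{formal field} consists of a proper ideal $J\subset O$ and a vector field $\hat\xi$ tangent to $E$, whose coefficients lie in the $J$-adic completion $\hat O$ and generate $J\hat O$. We write $Z$ for the real zero set of $J$.

An \emph{approximant of order $K$} is an analytic field tangent to $E$ and congruent to $\hat\xi$ modulo $J^{K+1}$. A \emph{representative} of it at $z\in Z$ is a $C^K$ field $\xi$ near $z$, tangent to $E$, with the same $K$-jet at every point of $Z$.

\begin{lemma}\label{lm:real}
Let $J\ne0$. There are a real analytic manifold $\NC$ and a proper analytic map $\pi$ from $\NC$ onto a neighbourhood of $0$ with the following properties.
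\begin{enumerate}[(i)]
\item $E'=\pi^{-1}(E\cup Z)$ is a normal crossings divisor.
\item A union $\NC^+$ of components of $\NC\setminus\pi^{-1}(Z)$ is mapped diffeomorphically onto the complement of $Z$.
\item Near each $p\in\pi^{-1}(0)$ there is a function $s$, positive on $\NC^+$, such that $\pi^*\hat\xi/s$ is tangent to $E'$ and elementary at $p$. The function $s$ is a unit times a Laurent monomial in the equations of $\pi^{-1}(Z)$. The coefficients of $\pi^*\hat\xi/s$ lie in the $J$-adic completion of the local ring at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{th:reduction} to the normalized blow-up of $J\hat O$, with $U$ the complement of its zero locus. The resulting model is given by fractional ideals lying between two powers of $J$. So it descends to a model $(Y,D)$ over $O$.

On an affine open set where $ND$ has an equation $g$, normalize the cover $s^{2N}=g^2$. Resolve this cover together with the preimage of $E\cup V(J)$. By (e), this commutes with the regular morphism $O\to\hat O$, and $\hat\xi/s$ lifts. The lift is elementary by (b).

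On overlaps, the real points of these resolutions are identified by $s_1=|g_1/g_2|^{1/N}s_2$, again by functoriality. They glue to $\NC$. Off $Z$ it is the trivial double cover $s=\pm|g|^{1/N}$, and we take $\NC^+=\{s>0\}$.
\end{proof}

Let $\g$ be a trajectory of a representative $\xi$, converging to a point of $Z$. We call it \emph{$M$-straight} if it is stationary, or if the following holds. For every transported field $B\ni\xi(\g)$ there is a non-oscillating pair $(\beta,B')$ such that, eventually,
\begin{equation}\label{eq:Mstraight}
|\g-\beta|+|B-B'|\le C\dist(\g,Z)^M .
\end{equation}

We say that $\xi$ has the \emph{cell property} at $z$ if every neighbourhood $U_0$ of $z$ contains a neighbourhood $U_1$ with the following property. For each subanalytic set $\Lambda\subset Z\cap U_1$ there are finitely many disjoint $C^k$ cells in $U_0$ such that:
\begin{itemize}
\item each cell is positively invariant and lies in one sign class;
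\item all trajectories in the cells tend to points of $\Lambda$;
\item every $M$-straight trajectory tending to a point of $\Lambda$ enters one of the cells.
\end{itemize}

\begin{proposition}\label{pro:cells}
For every formal field and every $k\geq1$ there are $K$ and $M$ with the following property. For each approximant of order $K$ there is a neighbourhood $V$ of $0$ such that all its representatives at points of $Z\cap V$ have the cell property.
\end{proposition}

The case $J=0$, which includes $n=0$, is settled by decomposing $\Lambda$ into subanalytic cells of stationary points. We prove the rest by induction on $n$, first for elementary fields and then in general.

\subsection{Elementary fields}\label{sec:elementary}

Suppose that the linear part of $\hat\xi$ at $0$ is not nilpotent.

\emph{Non-real spectrum.} If there is a non-real eigenvalue, the same is true at all points of $Z$ near $0$. Along a non-stationary $M$-straight trajectory, transport a full flag containing the tangent line. By \eqref{eq:Mstraight} this flag converges. Its limit is invariant under the linear part at the limit point, so that linear part has real spectrum. Thus only stationary trajectories occur, and we decompose $\Lambda$ as before.

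\emph{The formal centre manifold.} Now let the spectrum be real. The equations of $E$ are eigenvectors of the linear part. So we can choose linear coordinates $(x,y)$, $y=(y^s,y^u)$, which include these equations and separate the zero, negative and positive eigenvalues. Write the field as $a\partial_x+b\partial_y$. We solve
\begin{equation}\label{eq:invariance}
b(x,\varphi)=\varphi'\,a(x,\varphi).
\end{equation}

Use first an approximant modulo $J^2$. Let $y=\varphi_0(x)$ solve $b=0$, and put $a_0=a(x,\varphi_0)$ and $J_1=(a_0)$. Then $J=(a_0,y-\varphi_0)$. For $\varphi=\varphi_0+Qa_0$, equation \eqref{eq:invariance} holds modulo $J_1^2$ if
\[
b_yQ=(\varphi_0'+Qa_0')(1+a_yQ).
\]
At the origin $\varphi_0'=0$ and $a_y=0$, while $b_y$ is invertible and $a_0'$ is nilpotent. So the implicit function theorem gives a solution $Q$ with $Q(0)=0$.

For $j\ge2$, a correction $\psi$ with entries in $J_1^j$ changes the equation modulo $J_1^{j+1}$ by
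\[
b_y\psi-\varphi'a_y\psi-\psi'a .
\]
This expression is linear over $\R\{x\}/J_1$. The derivation $a\partial_x$ is topologically nilpotent, so by Artin--Rees it is nilpotent on $J_1^j/\m J_1^j$. By Nakayama's lemma, the expression defines an invertible operator.

We obtain a solution $\hat\varphi$ in the $J_1$-adic completion. Then $\hat\eta=a(x,\hat\varphi)\partial_x$ is a formal field in fewer variables, with ideal $J_1$. Its divisor is formed by the hyperplanes of $E$ whose equations are among the $x_i$. Its zero set $Z_1$ is the projection of $Z$.

Let $K_1,M_1$ be the constants given by induction for $\hat\eta$. Put $K=K_1+k+3$ and $M=M_1$.

\emph{The true centre manifold.} Choose $c>0$ smaller than the moduli of the non-zero eigenvalues, and then $\delta>0$ much smaller than $c/(K+M)$. Take $V$ so small that, at each $z\in Z\cap V$, the eigenvalues coming from zero have modulus less than $\delta$ and the others have real part of modulus greater than $c$.

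Cut off the non-linear part of a representative $\xi$ near $z$. The invariant manifold and foliation theorems \cite{HPS,CLL} give the following objects.
\begin{itemize}
\item Invariant $C^K$ graphs $W^c\subset W^{cs}$ over the variables $x$ and $(x,y^s)$. The first contains the zeros near $z$. The second contains all positive half-trajectories staying near $z$.
\item A $C^{K-1}$ retraction $\Pi:W^{cs}\to W^c$ that commutes with the flow and whose fibres are contracted at rate $c$.
\end{itemize}
In the coordinates $w=x\circ\Pi$ and $u=y^s-y^s\circ\Pi$, the flow on $W^{cs}$ is
\[
\dot w=\eta(w),\qquad\dot u=A(w,u)u .
\]
In suitable Euclidean norms, $|u|$ decreases at rate at least $c$, and $\eta$ has Lipschitz constant at most $\delta$ near $z$.

By the spectral gap, \eqref{eq:invariance} determines the $(K-1)$-jet of $W^c$ at each point of $Z$. Hence $\eta$ represents an approximant of $\hat\eta$ of order $K_1$, which depends only on the given approximant of $\hat\xi$.

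The cut-off preserves the hyperplanes of $E$ through $z$. Comparing growth rates gives three facts about an equation of $E$:
\begin{itemize}
\item if it is among the $y^u$, it vanishes on $W^{cs}$;
\item if it is among the $y^s$, it vanishes on $W^c$, and so it is one of the coordinates $u_i$;
\item if it is among the $x$, it has constant sign on the fibres of $\Pi$.
\end{itemize}

For each cell $W$ of $\eta$, associated with the projection of $\Lambda$, take the sets
\[
\{w\in W,\ |u|<\eps\}\cap(\text{a sign class}).
\]
Each is the product of $W$ with a relatively open convex set. So they are disjoint, positively invariant cells, and their trajectories tend to points of $\Lambda$.

\emph{Straightness descends.} Let $\g=(w,u)$ be $M$-straight with limit in $\Lambda$. It remains to show that $w$ is $M$-straight, and we may assume that $w$ is not stationary. Gronwall's inequality gives $\dist(w,Z_1)\ge C^{-1}e^{-\delta t}$, whereas $|u|\le Ce^{-ct}$. Hence
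\[
\dist(\g,Z)\le C\dist(w,Z_1).
\]

Let $B_1\ni\eta(w)$ be a transported field along $w$. Lift it to a transported field $B\ni\xi(\g)$ of the same dimension, tangent to $W^{cs}$. In the variational equation, the $w$-component of a vector of $B$ has size between $e^{-\delta t}$ and $e^{\delta t}$, up to constants. Its $u$-component is then $O(e^{-(c-2\delta)t})$.

So the projection of $(\g,B)$ to the $x$-space is within $Ce^{-ct/2}$ of $(w,B_1)$. This is at most $C\dist(w,Z_1)^M$, by the choice of $\delta$. Projecting the pair $(\beta,B')$ of \eqref{eq:Mstraight} gives the required non-oscillating pair.

\subsection{General fields}\label{sec:general}

Take $\pi$ from Lemma~\ref{lm:real}, and let $p\in\pi^{-1}(0)$. Off $V(J)$ the field $\pi^*\hat\xi/s$ has no zeros, so the ideal $J_p$ of its coefficients contains a power of $J$. If $J_p$ is the unit ideal, no trajectory converges to a point near $p$. Otherwise we have an elementary formal field with ideal $J_p$ and divisor $E'$. Its zero set $Z_p$ lies in $\pi^{-1}(Z)$. Section~\ref{sec:elementary} gives constants $K_p$ and $M_p$ for it.

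Pulling back a vector field and dividing by $s$ introduces poles of bounded order along $\pi^{-1}(Z)$. So an approximant of sufficiently high order lifts to an approximant of order $K_p$ at $p$. Let $V_p$ be the corresponding neighbourhood, and cover $\pi^{-1}(0)$ by finitely many $V_p$.

Choose $K$ large compared with all the orders involved. Given an approximant of order $K$, choose $V$ so small that two things hold. First, $\pi^{-1}(V)$ lies in the union of the $V_p$. Second, on $V$ the approximant is congruent, to the required orders, to the finitely many approximants used above. Then a representative $\xi$ at $z\in Z\cap V$ lifts to a representative at every zero lying over $z$.

\emph{Straightness lifts.} By \L ojasiewicz's inequality, there is $\ell$ such that the first two derivatives of $(\pi|_{\NC^+})^{-1}$ are bounded by $C\dist(\cdot,Z)^{-\ell}$. This map is subanalytic, so it preserves non-oscillating pairs.

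Let $M$ be large compared with $\ell$ and the $M_p$. Let $\g$ be a non-stationary $M$-straight trajectory, and let $\tilde\g$ be its lift to $\NC^+$. The lift of $\beta$ is non-oscillating and relatively compact, so it converges. Hence $\tilde\g$ converges, necessarily to a point of some $Z_p$. Since
\[
\dist(\g,Z)\le C\dist(\tilde\g,Z_p),
\]
the lift $\tilde\g$ is $M_p$-straight.

\emph{The cells.} Given $U_0$, apply the cell property at each zero over $z$, with a neighbourhood contained in $\pi^{-1}(U_0)$. Finitely many of the resulting smaller neighbourhoods cover all the zeros over some neighbourhood $U_1$ of $z$.

Given $\Lambda\subset Z\cap U_1$, partition the zeros in $\pi^{-1}(\Lambda)$ into subanalytic sets, one in each of these neighbourhoods. Take the corresponding cells. They are disjoint, because cells from different families have different limit points.

Each cell lies in a sign class of $E'$. So it is either contained in $\NC^+$ or disjoint from it. Keep the images under $\pi$ of the cells contained in $\NC^+$, and add a decomposition of $\Lambda$ into stationary cells compatible with $E$. This family has the required properties, and Proposition~\ref{pro:cells} is proved. \qed

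\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume $\xi\ne0$. It is a formal field, with $J$ the ideal of its coefficients and $E=\emptyset$. It is also its own approximant and representative. Straight trajectories are $M$-straight for every $M$. Apply Section~\ref{sec:general} with $z=0$ and $\Lambda=\{0\}$, and discard the stationary cell.
\end{proof}

\section{Miscellaneous examples}\label{sec:examples}

\subsection{Gradients}

\begin{lemma}\label{lm:symmetric}
Let $\g$ be a non-oscillating trajectory. Suppose that, in some subanalytic frame, the matrix $A(t)$ of its variational equation is the sum of a symmetric matrix and an integrable one. Then $\g$ is straight.
\end{lemma}

\begin{proof}
The subanalytic functions along $\g$ form a Hardy field. Extend it to a maximal Hardy field $H$. By \cite[Section~7.4]{ADH}, the system $\dot v=Av$ has a basis of complex solutions $v=e^{i\phi}m$, where $m\in H[i]^n$ and $\phi\in H$ is zero or unbounded.

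With $u=m/|m|$ we have
\[
\dot\phi=\operatorname{Im}(u^*Au)-\operatorname{Im}(u^*\dot u).
\]
The first term is integrable by hypothesis. The second is integrable because the real and imaginary parts of the entries of $u$ are bounded and eventually monotone. Hence $\phi=0$.

All real solutions therefore have entries in $H$, and so does the projector of every transported field.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gradient}]
In an analytic orthonormal frame, $A$ is the Hessian plus a connection term of size $O(|\dot\g|)$. A bounded non-oscillating curve has finite length, so this term is integrable. Apply Lemma~\ref{lm:symmetric} and Theorem~\ref{th:main}.
\end{proof}

\subsection{Infinitely many elliptic sectors}

Let $R=x\partial_x+y\partial_y+z\partial_z$ and $r^2=x^2+y^2+z^2$. Consider the polynomial field
\begin{align*}
\xi={}&(r^2-4z^2)(z^2+r^6)(r^2\partial_z-zR)+r^2(r^4+z^2y)(x\partial_y-y\partial_x)\\
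&-z^2\bigl(r^2x+z(r^2-4z^2)\bigr)R .
\end{align*}
Put $(u,v,h)=(x,y,z)/r$, and let $\theta$ be the angle in the $(x,y)$-plane. After the polar blow-up and division by $r^5$, the field is
\begin{align*}
\dot h&=(1-h^2)(1-4h^2)(h^2+r^4),\\
\dot\theta&=r+h^2v,\\
\dot r&=-rh^2\bigl(u+h(1-4h^2)\bigr).
\end{align*}

\begin{proof}[Proof of Theorem~\ref{th:example}]
We work in a small ball, outside the origin.

\emph{Crossing the equator.} The function $h$ is monotone along trajectories. In a band $|h|\le\frac12-\eps$ the integral $\int h^2dt$ is bounded, so $r$ changes only by a bounded factor. The passage from either edge of the band to $h=0$ takes a time comparable to $r^{-2}$. During it, $\theta$ changes by an amount comparable to $1/r$. In particular, $h$ tends to $\pm1$ or $\pm\frac12$ along every half-trajectory that stays in the ball.

\emph{The invariant cones.} On $h=\pm\frac12$, with $a=\sqrt3/8$, we have
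\[
\dot\theta=r+a\sin\theta,\qquad\dot r=-ar\cos\theta .
\]
This system has the first integral $r^2+2ar\sin\theta$. Its level curves are circles about a point at distance $a$ from the vertex. So no full orbit with $r>0$ stays in the ball. On the axis $h=\pm1$ we have $\dot r=\pm3r$. Hence the origin is an isolated singular point.

It follows that every half-trajectory staying in the ball converges to a point with $r=0$. This point is either a pole, or one of the four points $h=\pm\frac12$, $\theta\in\{0,\pi\}$. At the poles the linear part is $\pm3$ times the identity. At the other four points the eigenvalues are $a$, $-a$ and $\mp\frac34$.

By the Poincar\'e--Dulac normal form on the stable or unstable manifold, these half-trajectories are definable in $\R_{an,\exp}$. So they are non-oscillating. In an eigenbasis, the variational matrix is diagonal up to an exponentially small term. By Lemma~\ref{lm:symmetric} they are straight, and $\xi$ is non-monodromic.

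\emph{The loops.} A homoclinic loop in the ball that crosses the equator must come from $p=(h=-\frac12,\theta=\pi)$ and go to $q=(h=\frac12,\theta=0)$. The manifolds $W^u(p)$ and $W^s(q)$ are analytic surfaces transverse to $r=0$. Near $r=0$ they cut the annulus $h=0$ along embedded analytic arcs $\Gamma^-$ and $\Gamma^+$.

By the estimate for the passage, $\theta\to+\infty$ along $\Gamma^-$ and $\theta\to-\infty$ along $\Gamma^+$ as $r\to0$. In the universal cover of the annulus, $\Gamma^+$ therefore crosses infinitely many translates of $\Gamma^-$. The two arcs wind in opposite senses, so their tails do not coincide. By analyticity, the tails meet in a discrete set.

We obtain infinitely many isolated homoclinic loops shrinking to the origin. A connected elliptic stratum containing one of these loops is equal to it. So no small neighbourhood has a finite stratification.
\end{proof}

\begin{thebibliography}{99}

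\bibitem{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin, J. W\l odarczyk, \emph{Principalization on logarithmically foliated orbifolds}, arXiv:2503.00926.

\bibitem{AS} C. Alonso-Gonz\'alez, F. Sanz S\'anchez, \emph{Stratification of three-dimensional real flows II: A generalization of Poincar\'e's planar sectorial decomposition}, arXiv:2306.15822.

\bibitem{ADH} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{Maximal Hardy fields}, arXiv:2304.10846.

\bibitem{Bel} A. Belotto da Silva, \emph{Global resolution of singularities in 1-dimensional foliated spaces}, arXiv:1211.2308.

\bibitem{CMR} F. Cano, R. Moussu, J.-P. Rolin, \emph{Non-oscillating integral curves and valuations}, J. Reine Angew. Math. 582 (2005).

\bibitem{CMS} F. Cano, R. Moussu, F. Sanz, \emph{Pinceaux de courbes int\'egrales d'un champ de vecteurs analytique}, Ast\'erisque 297 (2004).

\bibitem{CRS} F. Cano, C. Roche, M. Spivakovsky, \emph{Reduction of singularities of three-dimensional line foliations}, arXiv:1009.1348.

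\bibitem{CLL} S.-N. Chow, X.-B. Lin, K. Lu, \emph{Smooth invariant foliations in infinite dimensional spaces}, J. Differential Equations 94 (1991).

\bibitem{DJK} T. Do, A. Jentzen, B. Kuckuck, \emph{On the gradient conjecture at infinity: Finite spherical length for gradient trajectories of definable potentials}, arXiv:2610.29211.

\bibitem{Dum} F. Dumortier, \emph{Singularities of vector fields on the plane}, J. Differential Equations 23 (1977).

\bibitem{GS} V. Guillemin, S. Sternberg, \emph{An algebraic model of transitive differential geometry}, Bull. Amer. Math. Soc. 70 (1964).

\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{Jac} N. Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem{KS} K. Kurano, K. Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. 61 (2021).

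\bibitem{Kur} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).

\bibitem{LM} Y. Loizides, E. Meinrenken, \emph{Singular Lie filtrations and weightings}, arXiv:2201.00442.

\bibitem{Mac} D. Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem{MP} M. McQuillan, D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013).

\bibitem{Mou} R. Moussu, \emph{Sur la dynamique des gradients. Existence de vari\'et\'es invariantes}, Math. Ann. 307 (1997).

\bibitem{NS} J. Novacoski, M. Spivakovsky, \emph{On the local uniformization problem}, arXiv:1509.06350.

\bibitem{Pan} D. Panazzolo, \emph{Resolution of singularities of real-analytic vector fields in dimension three}, Acta Math. 197 (2006).

\bibitem{Sei} A. Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. 16 (1966).

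\bibitem{Sza} Z. Szafraniec, \emph{On the stable set of an analytic gradient flow}, arXiv:2001.07192.

\bibitem{Tem} M. Temkin, \emph{Functorial desingularization over $\Q$: boundaries and the embedded case}, Israel J. Math. 224 (2018).

\end{thebibliography}

\end{document}
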